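\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bt}{\mathbf{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{\bf Long-range order in the thermodynamic limit\\
for systems with an arbitrary non-compact symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study classical spin systems on $\Z^d$ with an invariant nearest neighbor
interaction. The spins lie in a homogeneous space $G/K$, where $G$ is any
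unimodular, second countable, locally compact group and $K$ is compact. We prove:
(i) For $d\ge3$ there is a translation invariant Gibbs state at every
temperature. The symmetry is thus broken down to a compact subgroup, with true
long-range order.
(ii) In contrast to the finite lattice, the transfer operator of the infinite
system has normalizable ground states. For Riemannian symmetric spaces of any
rank they carry the whole spherical principal series.
(iii) For these spaces and $d=2$ there is always a state whose invariant
two-point function decays more slowly than any power.
(iv) Neither convexity nor positive definiteness of the interaction is needed.
In (i) the amenability of the lattice replaces all hypotheses on the geometry
of $G$.
\end{abstract}

\section{Introduction}

A lattice system with a compact symmetry group has a disordered phase: at high
temperature its Gibbs state is unique and invariant. If the group is not compact,
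the spin space carries no invariant probability measure, and no Gibbs state can
be invariant. This remark says little about order. It leaves open whether the
spins of a large system can gather around a point, as in a ferromagnet, or must
drift apart, so that no Gibbs state exists at all. We show that in three and more
dimensions an ordered state always exists.

Our starting point is the work of Niedermaier and Seiler \cite{NS} on systems
with a non-amenable symmetry and a finite spatial lattice. They showed that the
transfer operator has no normalizable ground state. For $G={\rm SO}_0(1,N)$ they
found that, under broad conditions, the generalized ground states carry a single
representation, the limit of the spherical principal series, whatever the
interaction. They left the thermodynamic limit as an open problem. They expected
that the ground state sector might fragment further there, and that a general
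no-go theorem should hold; see also \cite{chain,DNS}.

The known results on order concern special targets and interactions. Spencer and
Zirnbauer \cite{SZ} proved long-range order, with exponential moments, for the
hyperbolic plane with the standard action in $d\ge3$. Their proof rests on a
Gaussian integration in horospherical coordinates, which leaves a convex
effective action. For $d\le2$ the hyperbolic models obey a Mermin--Wagner theorem
\cite{BHS}. Even for $G=\R$ the usual proofs of order use convexity or some other
special form of the potential \cite{BLL,MP}. The infrared bound of \cite{FSS}
requires a quadratic coupling of suitable coordinates, and positive definiteness
of the rest of the bond weight.

Here $G$ is any unimodular, second countable, locally compact group, $K$ is a
compact subgroup, and the spins $q_x$, $x\in\Z^d$, lie in $Q=G/K$. The Boltzmann
weight is $\prod_{\langle xy\rangle}w(q_x,q_y)$. The function $w$ is continuous,
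strictly positive, symmetric and $G$-invariant, and it is integrable in the
sense of Definition~\ref{def}; we call such a $w$ a \emph{bond weight}. The
temperature is absorbed into $w$. On a Riemannian symmetric space the weights
$\exp(-\beta\cosh\dist)$ and $\exp(-\beta\dist^2)$ qualify for all $\beta>0$. On
a countable group every positive, symmetric, summable function does. Our $d$
counts all Euclidean directions, including time.

\begin{theorem}\label{T1}
Let $d\ge3$. For every $G/K$ and every bond weight there is a translation
invariant Gibbs state $\mu$ on $Q^{\Z^d}$. It can be chosen ergodic. Its
stabilizer $G_\mu$ is then compact, and the Gibbs states $g\mu$,
$gG_\mu\in G/G_\mu$, are mutually singular.
\end{theorem}

Here a Gibbs state is a probability measure, so the relative position of $q_0$
and $q_x$ is tight uniformly in $x$. The theorem covers all semisimple Lie groups
and their $p$-adic analogues. It also covers every countable group, including
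those with property (T) and those that admit no coarse embedding into Hilbert
space. The bound on $d$ cannot be lowered, since the Gaussian field on $\Z^2$
has no Gibbs state.

The counterpart of the $L^2$ setting of \cite{NS} is the invariant,
$\sigma$-finite measure $\bP=\int_G dg\,g\mu$. If it is reflection positive, the
Osterwalder--Schrader construction yields a Hilbert space $\cH$, a unitary
representation of $G$, and a transfer operator $0\le\bt\le1$ that commutes with
it.

\begin{theorem}\label{T2}
Let $d\ge3$. There is a translation invariant Gibbs state $\mu$ for which $\bP$
is reflection positive and the following holds.
\begin{itemize}
\item[(a)] $\bt$ has normalizable ground states: $\ker(1-\bt)\neq\{0\}$.
\item[(b)] If $Q$ is a Riemannian symmetric space of noncompact type, then
$\ker(1-\bt)$ contains a copy of the quasiregular representation $L^2(Q)$.
\end{itemize}
\end{theorem}

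The space $L^2(Q)$ is the direct integral of all spherical principal series
representations \cite{Helgason}. So the expected fragmentation takes place: the
one representation selected on a finite lattice becomes degenerate with the
entire series.

For symmetric spaces the method also gives rates, and it reaches $d=2$. A
\emph{pinned state} is a probability measure with $q_0=o:=eK$ that has the Gibbs
property away from the origin and gives translation invariant expectations to
$G$-invariant observables. Let $\Xi(q,q')$ be the spherical function of the limit
of the spherical principal series.

\begin{theorem}\label{T3}
Let $Q$ be a Riemannian symmetric space of noncompact type, and let the bond
weight satisfy $w\le C\exp(-c\dist^2)$ for some $C,c>0$.
\begin{itemize}
\item[(a)] For $d\ge3$ the state in Theorem~\ref{T2} can be chosen such that
$$\sup_x\E\dist(q_0,q_x)^p<\infty\qquad\text{for all }0<p<2.$$
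\item[(b)] For $d=2$ there is a pinned state such that, for all $0<p<2$,
$$\E\dist(q_0,q_x)^p\le C_p\log(2+|x|),\qquad
\E\,\Xi(q_0,q_x)\ge e^{-C_p(\log(2+|x|))^{1/p}}.$$
\end{itemize}
\end{theorem}

For comparison, spin correlations of the planar ${\rm O}(N)$ models decay at
least like a power at every temperature \cite{McS}. Part (b) reverses this
inequality.

The proof has two ingredients. The first is an infrared bound, with a constant
depending only on $d$, for an arbitrary function of the spin and an arbitrary
bounded nearest neighbor interaction. It applies the forward and backward
martingale decomposition of Lyons and Zheng \cite{LZ}, in the spirit of
\cite{NPSS}, across both coordinate and diagonal hyperplanes. Diagonal
reflections were used to sharpen infrared bounds for the Ising model in
\cite{ADC}. The Markov property that we need comes from an entropy argument; for
this idea see \cite{Foellmer}.

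Such a bound implies order only if there is a function of the spin that varies
slowly from site to site and still separates distant points of $Q$. For amenable
groups F\o lner sets provide one. For non-amenable groups no equivariant function
of the required kind exists. The second ingredient builds a non-equivariant one
from the spin system itself, using only that $\Z^d$ is amenable. It is a finite
volume relative of Zimmer's theorem that Poisson boundaries are amenable
\cite{Zimmer}, and it uses the entropy method of \cite{KV}. The function is then
switched on as an infinitesimal symmetry breaking perturbation.

Section 2 fixes the setting. Sections 3 and 4 contain the two ingredients and are
independent of each other. The three theorems are proved in Section 5, and
Section 6 lists what remains open.

\section{Spin systems with a locally compact target}

Throughout $d\ge2$. Haar measure is written $dg$, $du$ or $\vol$, and $Q$ carries
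its image measure.

\subsection{Bond weights and Gibbs states}

\begin{definition}\label{def}
A bond weight is a continuous function $w:Q\times Q\to(0,\infty)$ with
$w(q,q')=w(q',q)=w(gq,gq')$, such that $W(g):=w(o,go)$ satisfies
\begin{equation}\label{int}
\int_G dg\,\sup_{h,h'\in A}W(hgh')<\infty\qquad\text{for every compact }A\subset G.
\end{equation}
\end{definition}

By (\ref{int}), $W$ is bounded and vanishes at infinity. We normalize $W\le1$.
Then $V:=-\log W\ge0$ has compact sublevel sets.

For finite $\Lambda\subset\Z^d$ let $\gamma_\Lambda(\,\cdot\,|q)$ be the
probability measure on $Q^\Lambda$ with density proportional to the product of
$w$ over the bonds meeting $\Lambda$. A Gibbs state is a probability measure with
these conditional distributions. Choose a forest that joins every site of
$\Lambda$ to the boundary, and bound the remaining factors by $1$. By (\ref{int})
this gives an integrable majorant, locally uniformly in the boundary spins. Hence
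$\gamma_\Lambda$ is well defined and depends continuously on the boundary spins
in total variation.

A Gibbs state for spins $u_x\in G$ with weight $W(u_x^{-1}u_y)$ projects under
$q_x=u_xo$ to a Gibbs state on $Q$. We therefore work with spins in $G$, and
write $W$ also for the kernel $W(u^{-1}u')$.

\subsection{Cells}

The group has a left invariant metric $|u^{-1}u'|$ that induces its topology and
whose closed balls are compact \cite{Struble}. From a maximal $1$-separated set
we obtain a Borel partition of $G$ into \emph{cells} $U$ with centers $g_U$. Each
cell contains the open ball of radius $1/2$ about its center and lies in the
closed ball of radius $1$. A bounded set meets finitely many cells. We write
$[u]$ for the cell of $u$, and $H$ for entropy.

\begin{lemma}\label{cell}
There is a constant $C$ such that every random pair $(u,u')$ satisfies
$H([u']\,|\,[u])\le\E V(u^{-1}u')+C$.
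\end{lemma}

\begin{proof}
Let $\bar w(U,U')$ be the supremum of $W(u^{-1}u')$ over $U\times U'$. For every
$v\in U'$ it is at most the integrand of (\ref{int}) at $g=g_U^{-1}v$, with $A$
the closed ball of radius $2$. Integrate over $v\in U'$ and sum over $U'$. Since
the volumes of the cells are bounded below, $\sum_{U'}\bar w(U,U')\le e^C$ for
all $U$. Gibbs' inequality now gives
$H([u']\,|\,[u])\le C-\E\log\bar w([u],[u'])$, which proves the claim.
\end{proof}

\subsection{Periodic systems}

Let $\Lambda_L=(\Z/L\Z)^d$ with $L\ge4$, and fix a cell $U_*$. Put
\begin{equation}
Z_L=\int\prod_{x\in\Lambda_L}du_x\;1\{u_0\in U_*\}
\prod_{\langle xy\rangle}W(u_x^{-1}u_y),
\end{equation}
and let $P_L$ be the associated probability measure. As $G$ is unimodular, the
joint law of the $u_x^{-1}u_y$ does not depend on which site is confined to
$U_*$. It is thus invariant under the automorphisms of $\Lambda_L$.

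\begin{lemma}\label{energy}
There is a constant $C$ such that $|\log Z_L|\le CL^d$ and
$\E_{P_L}V(u_x^{-1}u_y)\le C$ for all $L$ and all bonds.
\end{lemma}

\begin{proof}
Confining all spins to $U_*$ gives the lower bound on $Z_L$. Integration along a
spanning tree $\mathcal T$ gives
\begin{equation}\label{tree}
Z_L\;\E_{P_L}\exp\sum_{\langle xy\rangle\notin\mathcal T}V(u_x^{-1}u_y)
=\vol(U_*)\Big(\int_G W\Big)^{L^d-1}.
\end{equation}
Since $V\ge0$, this bounds $Z_L$ from above. At least $(d-1)L^d$ bonds lie outside
$\mathcal T$, and all bonds have the same mean energy. So Jensen's inequality
gives the second assertion.
\end{proof}

We shall also meet \emph{bounded models} $(\Omega,\tilde w)$. Here $\Omega$ is a
standard Borel space with a finite measure, and $\tilde w$ is a symmetric
measurable weight with $\log\tilde w$ bounded. The pressure $p(\Omega,\tilde w)$
is the limit of the logarithm of the partition function per site. It exists and
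is the same along all periodic quotients of $\Z^d$ whose shortest period tends to
infinity, because these can be cut into large cubes at a vanishing cost per site.

\section{An infrared bound for arbitrary interactions}

Fix a bounded model $(\Omega,\tilde w)$ and a bounded measurable map
$\chi:\Omega\to\R^n$. Write $\chi_x=\chi(u_x)$. For $J>0$ let $\nu_{J,L}$ be the
probability measure on $\Omega^{\Lambda_L}$ with weight
\begin{equation}\label{nu}
\prod_{\langle xy\rangle}\tilde w(u_x,u_y)\prod_y b_y,\qquad
b_y=\prod_{a=1}^n\cosh^2\Big(J\sum_{z\sim y}\chi^a_z\Big).
\end{equation}
It is invariant under all automorphisms of $\Lambda_L$. Put $\cR(x)=1$ for
$d\ge3$ and $\cR(x)=\log(2+|x|)$ for $d=2$.

\begin{proposition}\label{IR}
There is a constant $C_d$, depending only on $d$, such that for every $x\in\Z^d$
\begin{equation}
\limsup_{J\to0}\,\limsup_{L\to\infty}\Big[\E\|\chi_x-\chi_0\|^2
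-C_d\,\cR(x)\,\E\|\chi_{e_1}-\chi_0\|^2\Big]\le0,
\end{equation}
where $\E$ refers to $\nu_{J,L}$.
\end{proposition}

\subsection{Auxiliary spins and layers}

Attach to each site $y$ two vectors $\zeta_y,\zeta'_y\in\{\pm1\}^n$, with uniform
a priori distribution. Multiply the weight of the bond $\langle yz\rangle$ by
$$\exp J\big[(\zeta_y+\zeta'_y)\cdot\chi_z+(\zeta_z+\zeta'_z)\cdot\chi_y\big].$$
This is again a bounded model, with spins $(u,\zeta,\zeta')$, and its
$u$-marginal is $\nu_{J,L}$. Given the $u$'s, the components of all auxiliary
spins are independent. Both $\zeta^a_y$ and $\zeta'^a_y$ have mean
$\tanh(J\sum_{z\sim y}\chi^a_z)$. In this section $\E$ refers to the extended
model.

Let $l(x)$ be one of the linear forms $x_i$ or $x_i\pm x_j$, $i\ne j$. The
\emph{layers} $\{l=t\}$, $t\in\Z/L\Z$, have $\ell=L^{d-1}$ sites each. Every bond
lies in a layer or joins consecutive layers. For each $t$ the torus has a
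reflection that fixes layer $t$ pointwise and exchanges the layers $t\pm s$. Let
$\sigma_t$ be the configuration of extended spins in layer $t$.

For a site $y$ in layer $t$, let $X^+(y)$, $X^0(y)$ and $X^-(y)$ be the sums of
$\chi_z$ over the neighbors $z$ of $y$ in the layers $t+1$, $t$ and $t-1$. The
reflection shows that
\begin{equation}\label{alpha}
\E[X^+(y)\,|\,\sigma_t]=\E[X^-(y)\,|\,\sigma_t]=:\alpha(y).
\end{equation}
On a torus the layers do not form a Markov chain. The auxiliary spins serve to
restore as much of the Markov property as we need.

\subsection{An approximate Markov property}

\begin{lemma}\label{markov}
Let $y$ lie in layer $0$, and put
$A_s=\E[X^+(y)\,|\,\sigma_0,\sigma_{-1},\dots,\sigma_{-s}]$. For every $s$,
$$\lim_{J\to0}\,\limsup_{L\to\infty}\,\E\|A_s-\alpha(y)\|^2=0.$$
\end{lemma}

\begin{proof}
Fix $J$ and $s\ge0$. In this proof $o(\cdot)$ refers to $L\to\infty$. Normalize
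the a priori measure to mass one and take entropies relative to it, so that they
are nonpositive. Let $p$ be the pressure of the extended model.

Let $T(\sigma_0,\sigma_1)$ be the product of the weights of the bonds between the
two layers, and of the square roots of the weights of the bonds inside them. We
view $T$ also as an integral operator. The number ${\rm Tr}\,(TT^*)^L$ is the
partition function on a periodic quotient of $\Z^d$ with $2L\ell$ sites, whose
shortest period tends to infinity. Therefore
\begin{equation}\label{norm}
\log\|T\|\le\ell p+o(\ell).
\end{equation}

Put $h_s=H(\sigma_1\,|\,\sigma_0,\dots,\sigma_{-s})$. Since the interaction is
bounded, $h_s\ge-C\ell$. The logarithm of the partition function on $\Lambda_L$
equals the total entropy plus $L\,\E\log T$. By the chain rule and translation
invariance, the total entropy is at most $(L-s-1)h_s$. Hence
\begin{equation}\label{low}
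h_s+\E\log T\ge\ell p-o(\ell).
\end{equation}

Now sample $(\sigma_0,\dots,\sigma_{-s})$, and then two conditionally independent
copies $\tau,\tau'$ of $\sigma_1$. Let $P$ be the law of $(\sigma_0,\tau,\tau')$.
Then $H(P)\ge H(\sigma_0)+2h_s$. Let $\varphi^2$ be the density of $\sigma_1$,
with $\varphi\ge0$, and let $P^*$ be the probability measure with density
$$\varphi(\tau)\,T(\sigma_0,\tau)\,T(\sigma_0,\tau')\,\varphi(\tau')\big/\|T\varphi\|^2.$$
We have $H(\sigma_1)=H(\sigma_0)$ and $\|\varphi\|=1$. So (\ref{norm}) and
(\ref{low}) bound the relative entropy:
\begin{align}
D(P\|P^*)&=-H(P)+H(\sigma_1)-2\,\E\log T+2\log\|T\varphi\|\nonumber\\
&\le-2\big(h_s+\E\log T\big)+2\log\|T\|\le o(\ell).\label{KL}
\end{align}

Let $\mathcal F$ be generated by $\tau$, $\tau'$ and the $u$'s of layer $0$.
Write $X(\tau)$ and $X(\tau')$ for $X^+(y)$ evaluated in the two copies. Under
$P^*$, given $\mathcal F$, the components of the auxiliary spins of layer $0$ are
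independent. Those at $y$ have means
$\tanh\big(J[X^0(y)+X(\tau)+X(\tau')]^a\big)$.

Relative entropy with respect to a product measure is superadditive, and $P$ is
invariant under translations within the layer. By (\ref{KL}) and Pinsker's
inequality, the conditional laws of $(\zeta_y,\zeta'_y)$ given $\mathcal F$ under
$P$ and under $P^*$ therefore differ by $o(1)$ in total variation, in $P$-mean.
Apply this to the bounded observable
$$B=\big(\zeta_y-JX^0(y)\big)\cdot\big(\zeta'_y-JX^0(y)\big).$$
Since $\tanh t=t+O(t^3)$, we get
\begin{align}
\E_PB&=J^2\,\E_P\|X(\tau)+X(\tau')\|^2+O(J^4)+o(1)\nonumber\\
&=2J^2\big(\E\|X^+(y)\|^2+\E\|A_s\|^2\big)+O(J^4)+o(1).\label{B}
\end{align}
The constant in $O(J^4)$ depends only on $d$, $n$ and $\sup\|\chi\|$.

The observable $B$ is a function of $\sigma_0$ alone, so the left side of
(\ref{B}) does not depend on $s$. Compare with $s=0$, where $A_0=\alpha(y)$:
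$$\E\|A_s-A_0\|^2=\E\|A_s\|^2-\E\|A_0\|^2=O(J^2)+J^{-2}o(1).\qedhere$$
\end{proof}

By reflection, the same holds for $X^-(y)$ given $\sigma_0,\dots,\sigma_s$.

\subsection{Proof of Proposition \ref{IR}}

Now $o(1)$ denotes a quantity that vanishes when first $L\to\infty$ and then
$J\to0$. We write $\|Y\|_2^2=\E\|Y\|^2$. Fix a finitely supported $v:\Z^d\to\R$,
and put $D(y)=X^+(y)-X^-(y)$. We claim that, for each of the forms $l$,
\begin{equation}\label{LZ}
\Big\|\sum_yv(y)D(y)\Big\|_2^2\le
2\sum_t\Big\|\sum_{l(y)=t}v(y)D(y)\Big\|_2^2+o(1).
\end{equation}

To see this, let $\xi_t^\pm=\sum_{l(y)=t}v(y)\big(X^\pm(y)-\alpha(y)\big)$. This
is a bounded function of $\sigma_t$ and $\sigma_{t\pm1}$, and the sum of $vD$
over layer $t$ equals $\xi_t^+-\xi^-_t$. Use Lemma~\ref{markov} with $s$ larger
than the range of $l$ on the support of $v$. It shows that $\xi_t^+$ is
orthogonal, up to $o(1)$, to $\xi_t^-$ and to all $\xi^+_{t'}$ with $t'<t$. The
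mirror statement holds for $\xi_t^-$. Also $\|\xi_t^+\|_2=\|\xi_t^-\|_2$ by
reflection. Thus, up to $o(1)$,
$$\Big\|\sum_t\xi_t^\pm\Big\|_2^2=\sum_t\|\xi_t^+\|_2^2,\qquad
\|\xi_t^+-\xi_t^-\|_2^2=2\|\xi_t^+\|^2_2.$$
The triangle inequality gives (\ref{LZ}).

Put $D_i(y)=\chi_{y+e_i}-\chi_{y-e_i}$. For $l=x_i$ we have $D=D_i$, and for
$l=x_i\pm x_j$ we have $D=D_i\pm D_j$. Suppose that the coordinate $y_i$ is
constant on the support of $v$, and let $j\neq i$. On this support the layers of
$x_i\pm x_j$ are the sets on which $y_j$ is constant. Write
$D_i=\frac12(D_i+D_j)+\frac12(D_i-D_j)$ and apply (\ref{LZ}) to both terms. The
parallelogram identity then gives
\begin{equation}\label{step}
\Big\|\sum_yvD_i\Big\|_2^2\le2\sum_t\bigg(\Big\|\sum_{y_j=t}vD_i\Big\|_2^2
+\Big\|\sum_{y_j=t}vD_j\Big\|_2^2\bigg)+o(1).
\end{equation}
In every sum on the right both $y_i$ and $y_j$ are constant. So the step can be
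repeated with a new coordinate in place of $j$.

For general $v$, apply (\ref{LZ}) once with $l=x_i$, and then (\ref{step}) $d-1$
times. Only single sites remain. With $\Gamma=\E\|\chi_{e_1}-\chi_0\|^2$ we have
$\|D_j(y)\|_2^2\le4\Gamma$, and hence
\begin{equation}\label{flow}
\Big\|\sum_yv(y)D_i(y)\Big\|_2^2\le2\cdot4^d\,\Gamma\sum_yv(y)^2+o(1).
\end{equation}

Let $x\in2\Z^d$. The effective resistance between $0$ and $x$ in the lattice
$2\Z^d$ is at most $C\cR(x)$; see \cite{LP}. So there is a finitely supported
unit flow from $0$ to $x$ in this lattice with energy at most $2C\cR(x)$. Let
$v_i(y)$ be its value on the edge from $y-e_i$ to $y+e_i$. Then
$\chi_x-\chi_0=\sum_i\sum_yv_i(y)D_i(y)$, and (\ref{flow}) gives the assertion.
A general $x$ is within $d$ steps of $2\Z^d$. \qed

\section{Slowly varying functions on the group}

We now construct the function to which Proposition~\ref{IR} will be applied. In
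the next statement the radii $R_k$ do not depend on $m$ or $\kappa$. This
uniformity is what produces order in the limit.

\begin{proposition}\label{reiter}
There are a number $f$ and radii $R_1,R_2,\dots$ such that $p(F,W)\le f$ for
every finite union $F$ of cells, and the following holds. For all $m\ge1$ and
$\kappa>0$ there are a finite union $F'$ of cells and a map $\chi$ from $G$ to a
Hilbert space, constant on cells, with
\begin{itemize}
\item[(a)] $\|\chi\|^2\le2^{m+1}$;
\item[(b)] $\|\chi(u)-\chi(u')\|^2\ge2^k$ whenever $|u^{-1}u'|>R_k$ and $k\le m$;
\item[(c)] $p\big(F',\,W(u^{-1}u')\,e^{-\kappa\|\chi(u)-\chi(u')\|^2}\big)
\ge f-(d+1)\kappa$.
\end{itemize}
\end{proposition}

The proof occupies this section. Constants $C$ depend only on $d$, $G$ and $W$.

\subsection{Saturation of information}

Let $L$ be a power of $2$, sample $u$ from $P_L$, and put $U_x=[u_x]$. For
$2\le2^j\le L$, divide the torus into dyadic cubes of side $2^j$. Let $\Sigma_j$
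be the set of their boundary sites, that is, of the sites with some coordinate
congruent to $0$ or $-1$ modulo $2^j$. The sets $\Sigma_j$ are connected, contain
the origin, and decrease with $j$. Also $|\Sigma_j|\le2d\,2^{-j}L^d$.

Let $z_j=(U_x)_{x\in\Sigma_j}$. Recall that $U_0=U_*$. The chain rule along a
spanning tree of $\Sigma_j$, with Lemmas~\ref{cell} and \ref{energy}, gives
\begin{equation}\label{skel}
H(z_j)\le C\,2^{-j}L^d.
\end{equation}

Independently of the spins, choose a uniformly random bond $\{x',x'+e_i\}$, and
label its ends $x,y$ in random order. Let $B_j$ be the cube of side $2^j$ that
contains $x'$, and let $c_j\in\Sigma_j$ be its lowest corner. Put
$$Y_j=(B_j,z_j),\qquad a_j^L=H(U_y\,|\,U_x,Y_j).$$
Both $Y_{j+1}$ and $U_{c_j}$ are functions of $Y_j$. Hence $a_j^L$ is
nondecreasing in $j$. By Lemmas~\ref{cell} and \ref{energy} it lies in $[0,C]$.

Pass to a sequence of $L$ along which $a_j^L\to a_j$ for every $j$, and
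$L^{-d}\log Z_L\to f$. By left invariance, the partition function of $(F,W)$ on
$\Lambda_L$ is at most $Z_L\vol(F)/\vol(U_*)$. This proves $p(F,W)\le f$.

The sequence $a_j$ is nondecreasing and bounded. For each $k$ fix $i_k$ with
\begin{equation}\label{sat}
\sup_ja_j-a_{i_k}<16^{-k}/64.
\end{equation}
The sites $x$ and $c_{i_k}$ are joined by at most $d\,2^{i_k}+1$ bonds. By
Lemma~\ref{energy} the increments along bonds are tight uniformly in $L$. So we
can fix $r_k$ such that, for all $L\ge2^{i_k}$,
\begin{equation}\label{rad}
\Pr\big(\text{the centers of }U_x\text{ and }U_{c_{i_k}}
\text{ are more than }r_k\text{ apart}\big)\le4^{-k}/8.
\end{equation}
We set $R_k=2r_k+2$.

\subsection{The function $\chi$}

Let $m$ and $\kappa$ be given. Take $j>\max_{k\le m}i_k$ large, and then $L$ large
in our sequence. By (\ref{sat}) we may assume $a_j^L-a^L_{i_k}\le16^{-k}/32$ for
all $k\le m$.

For each value of $Y_j$ and each cell $U$, define a probability vector on the set
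of cells by
$$\lambda_k(U)=\text{law of }U_{c_{i_k}}\text{ given }U_x=U\text{ and }Y_j.$$
If the condition has probability zero, put $\lambda_k(U)=\delta_U$. Note that the
position of the bond inside $B_j$ is not part of the condition. The labels $x,y$
were assigned in random order, so conditioning on $U_y=U$ gives the same vector.

Let $\hat\lambda_k$ be the law of $U_{c_{i_k}}$ given $(U_x,U_y,Y_j)$. The
conditional mutual information satisfies
$$I(U_y;U_{c_{i_k}}\,|\,U_x,Y_j)\le I(U_y;Y_{i_k}\,|\,U_x,Y_j)=a_j^L-a^L_{i_k}.$$
By Pinsker's inequality,
$\E\|\hat\lambda_k-\lambda_k(U_x)\|_1\le\big(2(a_j^L-a^L_{i_k})\big)^{1/2}\le4^{-k}/4$.
The same holds with $y$ in place of $x$. Hence
\begin{equation}
\E\|\lambda_k(U_x)-\lambda_k(U_y)\|_1\le4^{-k}/2.
\end{equation}

Obtain $\lambda'_k(U)$ from $\lambda_k(U)$ by moving to $U$ all the mass that
lies on cells whose centers are more than $r_k$ away from $g_U$. By (\ref{rad}),
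$\E\|\lambda'_k(U_x)-\lambda_k(U_x)\|_1\le4^{-k}/4$, and likewise at $y$. So
$\E\|\lambda'_k(U_x)-\lambda'_k(U_y)\|_1\le4^{-k}$. Define
\begin{equation}
\chi^{Y_j}(u)=\bigoplus_{k=1}^m2^{k/2}\sqrt{\lambda'_k([u])}\,,
\end{equation}
where the square roots are unit vectors in $\ell^2$ of the set of cells.

Property (a) holds for every value of $Y_j$. So does (b), because
$\lambda'_k([u])$ and $\lambda'_k([u'])$ have disjoint supports when
$|u^{-1}u'|>R_k$. Since $\|\sqrt\lambda-\sqrt{\lambda'}\|_{\ell^2}^2\le
\|\lambda-\lambda'\|_1$, we also have
\begin{equation}\label{slow}
\E\big\|\chi^{Y_j}(u_x)-\chi^{Y_j}(u_y)\big\|^2\le\sum_k2^{-k}\le1.
\end{equation}

\subsection{The pressure bound}

It remains to find one value of $Y_j$ for which (c) holds. Put $S=2^j$. For a
dyadic cube $B$ of side $S$ and a value $z$ of $z_j$ of positive probability, let
$$\mathcal E_{B,z}(u)=\sum_{\langle xy\rangle\subset B}
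\|\chi^{B,z}(u_x)-\chi^{B,z}(u_y)\|^2,$$
$$Z_{B,z}=\int\prod_{x\in B}du_x\;1\{[u_x]=z_x\text{ on }B\cap\Sigma_j\}\;
e^{-\kappa\mathcal E_{B,z}(u)}\prod_{\langle xy\rangle\subset B}W(u_x^{-1}u_y).$$
Dropping the factors $W\le1$ between different cubes gives
$$Z_L\;P_L(z_j=z)\;\E\Big[e^{-\kappa\sum_B\mathcal E_{B,z}}\,\Big|\,z_j=z\Big]
\le\prod_BZ_{B,z}.$$
Take logarithms, apply Jensen's inequality, and average over $z$. By (\ref{slow})
the mean of $\sum_B\mathcal E_{B,z_j}$ is at most $dL^d$. With (\ref{skel}) we
obtain
$$\sum_B\E\log Z_{B,z_j}\ge\log Z_L-CL^d/S-d\kappa L^d.$$
There are $(L/S)^d$ cubes. So some pair $(B,z)$ satisfies
\begin{equation}\label{good}
S^{-d}\log Z_{B,z}\ge L^{-d}\log Z_L-C/S-d\kappa.
\end{equation}
We take $\chi=\chi^{B,z}$. By monotone convergence there is a finite union $F'$
of cells, containing those prescribed by $z$, such that confining all spins of
$B$ to $F'$ lowers the left side of (\ref{good}) by at most $\kappa/4$.

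Now tile a large torus, with side a multiple of $2S$, by cubes of side $S$. Copy
the prescribed boundary cells from cube to cube by reflection. A bond between two
cubes joins mirror image sites, whose spins lie in the same cell. On such a bond
$\chi$ does not change, and $W\ge\min_{|g|\le2}W(g)>0$. These bonds have density
$d/S$. The pressure in (c) is therefore at least
$$L^{-d}\log Z_L-C/S-d\kappa-\kappa/4.$$
For $j$ and then $L$ large, this exceeds $f-(d+1)\kappa$. Proposition~\ref{reiter}
is proved. \qed

\section{The thermodynamic limit}

\subsection{Existence of Gibbs states}

Fix $m\ge1$, put $\kappa=8^{-m}$, and take $F'$ and $\chi$ from
Proposition~\ref{reiter}. Let $F$ be a finite union of cells that contains all
points within distance $m$ of $F'$. On $F$ consider the bounded model
\begin{gather*}
\tilde w=We^{-\kappa\pi},\\
\pi(u,u')=\|\chi(u)-\chi(u')\|^2+2^m\big(1\{u\notin F'\}+1\{u'\notin F'\}\big).
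\end{gather*}
By (a), $\sup\kappa\pi\to0$ as $m\to\infty$. By (c),
$p(F,\tilde w)\ge f-(d+1)\kappa$.

The map $\chi$ takes finitely many values on $F$, so Proposition~\ref{IR} applies
to it. Choose $J$ small and then an even $L>4m$ large, and put $\nu_m=\nu_{J,L}$.
We can arrange that
\begin{itemize}
\item $0\le\log b_y\le\kappa$;
\item the partition functions of $(F,W)$ and $(F,\tilde w)$ on $\Lambda_L$
reproduce their pressures to within $\kappa$ per site;
\item $\E\|\chi_x-\chi_0\|^2\le C_d\cR(x)\,\E\|\chi_{e_1}-\chi_0\|^2+1$ for all
$|x|_\infty\le m$.
\end{itemize}

Let $Z_\nu$ be the normalization of $\nu_m$, and $Z_F$ the partition function of
$(F,W)$. Then
\begin{equation}\label{Znu}
\log Z_\nu\ge L^d\big(f-(d+2)\kappa\big),\qquad\log Z_F\le L^d(f+\kappa).
\end{equation}
Moreover $Z_F/Z_\nu=\E_{\nu_m}\exp\big(\kappa\sum_{\langle xy\rangle}\pi-\sum_y\log b_y\big)$.
Jensen's inequality gives $d\,\E_{\nu_m}\pi\le d+4$, so $\E_{\nu_m}\pi\le3$ on
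every bond. It follows that
\begin{equation}\label{wall}
\nu_m(u_0\notin F')\le3\cdot2^{-m},
\end{equation}
and that $\E\|\chi_x-\chi_0\|^2\le3C_d\cR(x)+1$. By property (b),
\begin{equation}\label{tight}
\nu_m\big(|u_0^{-1}u_x|>R_k\big)\le2^{-k}\big(3C_d\cR(x)+1\big)
\qquad(k\le m,\ |x|_\infty\le m).
\end{equation}

\begin{lemma}\label{DLR}
For each finite $\Lambda$, the conditional law of $u_\Lambda$ under $\nu_m$, given
the other spins, differs from $\gamma_\Lambda(\,\cdot\,|u)$ by a total variation
distance whose $\nu_m$-mean tends to $0$ as $m\to\infty$.
\end{lemma}

\begin{proof}
The conditional law arises from $\gamma_\Lambda$ by restricting to $F^\Lambda$ and
reweighting with a factor that tends to $1$ uniformly. So it suffices to show that
$\gamma_\Lambda(F^\Lambda|u)\to1$ in probability. By (\ref{wall}), the boundary
spins lie in $F'$ with probability tending to one. By (\ref{tight}), their relative
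positions are tight. As $\gamma_\Lambda$ is $G$-covariant and continuous in the
boundary spins, the distance under $\gamma_\Lambda$ between the inner spins and a
boundary spin is tight as well. Since $F$ contains the $m$-neighborhood of $F'$,
the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $d\ge3$, so that $\cR=1$. Sample $u$ from $\nu_m$ and extend it periodically.
Independently choose $z$ uniformly among the sites with $|z|_\infty\le m/2$. Let
$\mu_m$ be the law of $(u_z^{-1}u_x)_{x\in\Z^d}$. By (\ref{tight}) and translation
invariance, each one-site marginal of the sequence $\mu_m$ is tight. Let $\mu$ be
a weak subsequential limit.

Translating $\mu_m$ by a unit vector amounts to shifting the range of $z$. This
changes $\mu_m$ by $O(1/m)$ in total variation, so $\mu$ is translation invariant.

Let $\Lambda$ be finite, and let $h$ be a bounded continuous local function. With
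probability tending to one, $z\notin\Lambda$. In that case left multiplication by
$u_z^{-1}$ commutes with $\gamma_\Lambda$. Lemma~\ref{DLR} then gives
$\mu_m(h)-\mu_m(\gamma_\Lambda h)\to0$. The function $\gamma_\Lambda h$ is again
bounded, continuous and local. Hence $\mu(h)=\mu(\gamma_\Lambda h)$, and $\mu$ is
a Gibbs state. We project it to $Q$ and keep the name $\mu$.

Almost every ergodic component of $\mu$ is a Gibbs state \cite[Ch.~14]{Georgii}.
Let $\mu'$ be one of them, and let $A\subset Q$ be compact with
$\mu'(q_0\in A)>1/2$. If $g\mu'=\mu'$, then $gA\cap A\ne\emptyset$. Since $G$ acts
properly on $Q$, the closed subgroup $G_{\mu'}$ is compact. Distinct translates
$g\mu'$ are distinct ergodic measures, and so are mutually singular.
\end{proof}

\subsection{The ground state sector}

Let $\mu$ be the limit just constructed, and $\bP=\int dg\,g\mu$. Let $\theta$ be
the reflection $x_1\mapsto-x_1$. The space $\cH$ is built from the functions in
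$L^2(\bP)$ of the spins with $x_1\ge0$, using the form
$(\Phi,\Psi)=\int d\bP\,\overline{\theta\Phi}\,\Psi$. The operator $\bt$ is
induced by the shift by $2e_1$.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\Phi$ be a continuous function of finitely many spins, with compact support.
Then $q\mapsto\int dg\,\Phi(gq)$ is bounded and continuous. It is $G$-invariant
because $G$ is unimodular. Hence, along our subsequence,
\begin{equation}\label{limP}
\int d\bP\,\Phi=\lim_m\int dg\;\E_{\nu_m}\Phi\big((gu_xo)_x\big).
\end{equation}
The measure $\nu_m$ is a marginal of a nearest neighbor model on an even torus.
Given the hyperplanes $x_1=0$ and $x_1=L/2$, the two halves of that model are
independent mirror images. So $\nu_m$ is $\theta$-invariant and reflection
positive. By (\ref{limP}) and density, so is $\bP$. The standard
Osterwalder--Schrader argument now shows that $\bt$ is a selfadjoint operator with
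$0\le\bt\le1$ that commutes with $G$.

(a) Choose a compact $A\subset Q$ with $\mu(q_0\in A)\ge3/4$, and a compact
neighborhood $O$ of the identity. Take $\psi\ge0$ in $C_c(Q)$ with $\psi=1$ on
$OA$. For all $t\ge0$,
$$\big(\psi(q_0),\bt^t\psi(q_0)\big)
=\E_\mu\int dg\,\psi(gq_0)\,\psi(gq_{2te_1})\ge\tfrac12\vol(O).$$
The powers $\bt^t$ converge strongly to the projection onto $\ker(1-\bt)$. This
projection is therefore nonzero.

(b) By the ergodic theorem, the empirical distribution of the spins in $[0,n]^d$
converges $\mu$-almost surely, hence $\bP$-almost everywhere, to a probability
measure $\varpi_q$ on $Q$. The reflected cubes give the same limit. Thus
$\varpi_q$ is $G$-equivariant, depends only on the half space $x_1\ge0$, and is
invariant under translations and under $\theta$. Consider the function
$$q'\longmapsto\int\varpi_q(dq'')\Big[\sqrt{1+\dist(q',q'')^2}-\sqrt{1+\dist(o,q'')^2}\,\Big].$$
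It is finite and tends to infinity with $\dist(o,q')$. It is strictly convex,
because $Q$ is simply connected and nonpositively curved. Its unique minimizer
$b(q)\in Q$ inherits the properties of $\varpi_q$ just listed. For
$\psi\in L^2(Q)$ we get
$$(\psi\circ b,\psi\circ b)=\E_\mu\int dg\,|\psi(g\,b(q))|^2=\|\psi\|^2,\qquad
\bt(\psi\circ b)=\psi\circ b.$$
So $\psi\mapsto\psi\circ b$ is an isometric intertwiner from $L^2(Q)$ into
$\ker(1-\bt)$.
\end{proof}

\subsection{Symmetric spaces}

We use the fact that $Q$ has Hilbert compression exponent one \cite{Tessera}. This
means that for each $0<p<2$ there are a map $\phi$ from $Q$ to a Hilbert space and
constants $c_p,C_p>0$ with
\begin{equation}\label{emb}
c_p\dist(q,q')^{p/2}-C_p\le\|\phi(q)-\phi(q')\|\le1+\dist(q,q').
\end{equation}
Taking a weighted direct sum along a sequence $p\uparrow2$, we obtain one map
$\phi$ that serves for all $p$.

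\begin{proof}[Proof of Theorem \ref{T3}]
Put $\tilde\phi(u)=\phi(g_{[u]}o)$. The distance between $uo$ and $g_{[u]}o$ is
bounded, so $\tilde\phi$ satisfies (\ref{emb}) up to additive constants. Repeat the
construction of $\nu_m$ with the same $\tilde w$, but apply Proposition~\ref{IR} to
$\chi\oplus\tilde\phi$ in place of $\chi$. The bounds (\ref{Znu}) and
$\E_{\nu_m}\pi\le3$ are unaffected.

Integration along a spanning tree, as in (\ref{tree}), gives
$$Z_\nu\;\E_{\nu_m}\exp\sum_{\langle xy\rangle\notin\mathcal T}V(u_x^{-1}u_y)
\le e^{\kappa L^d}\vol(F)\Big(\int_G W\Big)^{L^d-1}.$$
Take $L$ so large that $\vol(F)\le e^{L^d}$. By (\ref{Znu}) and Jensen's
inequality, $\E_{\nu_m}V$ is bounded uniformly in $m$. The hypothesis on $w$ then
bounds $\E_{\nu_m}\|\tilde\phi_{e_1}-\tilde\phi_0\|^2$ uniformly in $m$. The
infrared bound therefore yields
$$\E_{\nu_m}\|\chi_x-\chi_0\|^2+\E_{\nu_m}\|\tilde\phi_x-\tilde\phi_0\|^2\le C\,\cR(x)
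\qquad(|x|_\infty\le m).$$
So (\ref{tight}) persists, with another constant. By (\ref{emb}),
$$\E_{\nu_m}\dist(u_0o,u_xo)^p\le C_p\cR(x).$$
For $d\ge3$, part (a) follows from Fatou's lemma.

For $d=2$, take a weak limit point of the laws of $(u_0^{-1}u_xo)_x$; it exists by
(\ref{tight}). Lemma~\ref{DLR} gives the Gibbs property in every finite
$\Lambda\not\ni0$. Expectations of $G$-invariant observables are translation
invariant, because $\nu_m$ is. The limit is thus a pinned state, and it obeys the
moment bound in (b).

Finally, Harish-Chandra's integral formula represents $\Xi$ as an average of
exponentials of Lipschitz functions that vanish on the diagonal \cite{Helgason}.
Hence $\Xi\ge e^{-C\dist}$. With probability at least $1/2$ we have
$\dist(q_0,q_x)^p\le2C_p\log(2+|x|)$. This gives the lower bound on $\E\,\Xi$.
\end{proof}

\section{Conclusions and outlook}

In three and more dimensions, no non-compact unimodular symmetry and no nearest
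neighbor bond weight can keep the spins from ordering. The ordered state arises as
a limit of periodic systems with a vanishing symmetry breaking perturbation, and
it leaves only a compact subgroup unbroken. This is a no-go theorem of the kind
anticipated in \cite{NS}. It holds for amenable and non-amenable groups alike. The
geometry of the group enters only through the radii $R_k$, that is, through the
tails of the fluctuations.

Several questions are not settled here. We construct an ordered state, but we do
not prove that all boundary conditions lead to one, and we do not classify the
Gibbs states. For general groups the $R_k$ come from a compactness argument and
are not explicit. For symmetric spaces we control moments of the distance of order
below two, which is less than the exponential moments of \cite{SZ} for the
hyperbolic plane. In $d=2$ the one-loop renormalization group suggests distances
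of order $\log\log|x|$, well below the bound of Theorem~\ref{T3}. Finally, the use
of diagonal reflections ties the argument to isotropic nearest neighbor
interactions, so the continuous time Hamiltonians of \cite{NS} are not covered.

\end{document}
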